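\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pol}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Orthogonal polynomials in several variables]{On the strong asymptotics of orthogonal polynomials in several variables when the boundary is analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the strong asymptotics of Szeg\H o and Carleman for orthogonal polynomials to every strongly convex domain in $\C^n$ with real analytic boundary and every positive real analytic weight. Up to an exponentially small error, the reproducing kernel of the orthogonal polynomials of degree $k$ is an analytic kernel whose phase is the polarization of the Siciak extremal function. This holds outside the domain and in a fixed collar inside it. The proof turns the orthogonality relations into a linear recursion of Wiener--Hopf type, which we estimate by the method that Hezari and Xu used for Bergman kernel coefficients.
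\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\C^n$ be a bounded strongly convex domain with real analytic boundary. If $n=1$ we allow any Jordan domain with real analytic boundary. Let $\mu$ be surface measure on $\partial D$ or Lebesgue measure on $D$, multiplied by a density which is positive and real analytic on $\partial D$, respectively on $\overline D$. We put $\kappa=0$ in the first case, $\kappa=1$ in the second, and $d=n-1$. Let $\Pol_k\subset L^2(\mu)$ be the space of holomorphic polynomials of degree at most $k$. The \emph{orthogonal polynomials of degree $k$} form the space $W_k=\Pol_k\ominus\Pol_{k-1}$. It has no preferred basis when $n\geq2$, so we study its reproducing kernel $K_k(z,z')$. The \emph{Christoffel--Darboux kernel} is $\mathbf K_k=K_0+\dots+K_k$.

For $n=1$, Szeg\H o \cite{Sz} ($\kappa=0$) and Carleman \cite{Car} ($\kappa=1$, constant density) found the asymptotics of the orthogonal polynomials, with an exponentially small error, in a fixed neighborhood of $\C\setminus D$. For $\kappa=1$ and a general density the leading term is due to Suetin \cite{Su}. Hedenmalm and Wennman \cite{HW} gave a complete expansion, with errors $O(k^{-N})$, within distance $O(k^{-1}\log k)$ of $\C\setminus D$; see \cite{Hu} for finite regularity.

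For $n\geq2$ the general results concern roots and weak limits. Let
$$V_D(z)=\sup\Big\{\tfrac1k\log|f(z)|:\ k\geq1,\ f\in\Pol_k,\ \sup_D|f|\leq1\Big\}$$
be the Siciak extremal function. Then $\frac1{2k}\log\mathbf K_k(z,z)\to V_D(z)$ (see \cite{Zr,Bl,BS}), and $\mathbf K_k(z,z)\,d\mu/\dim\Pol_k$ tends weakly to the equilibrium measure \cite{BBW}. If $D$ and $\mu$ are invariant under $z\mapsto e^{i\theta}z$, then $W_k$ consists of homogeneous polynomials and the Bergman kernel expansion \cite{Cat,Ze} applies. To our knowledge, outside symmetric or explicitly solvable cases, not even the leading term of $K_k$ was known. The purpose of this paper is to prove the theorems of Szeg\H o and Carleman in all dimensions.

The exterior conformal map is replaced by a map of Lempert \cite{Le85}, recalled in Section \ref{sec phase}. Let $\rho(x)=\lim_{\lambda\to\infty}(V_D(\lambda x)-\log|\lambda|)$ and $\Sigma=\{\rho=0\}$. There is a real analytic diffeomorphism
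$$F:\{\rho\geq0\}\to\C^n\setminus D,\qquad V_D\circ F=\rho,\qquad F(x)=x+O(1),$$
which is holomorphic on each complex line through $0$. The images of these lines are called \emph{leaves}. We continue $F$ analytically across $\Sigma$ and set $V=\rho\circ F^{-1}$ and $\varpi(z)=[F^{-1}(z)]\in\PP^d$. Thus $\{V\geq-\delta\}$ is the union of $\C^n\setminus D$ and an inner collar of $\partial D$.

On the circle bundle $\Sigma\to\PP^d$ we use the measure $d\sigma=\frac{d\theta}{2\pi}\wedge\frac1{d!}\big(\frac{i}{\pi}\partial\bar\partial\rho\big)^d$. Define $w$ by
$$F^*\mu=w(x)\,d\sigma(x)\quad(\kappa=0),\qquad F^*\mu=w(e^sx)\,ds\,d\sigma(x)\quad(\kappa=1),$$
where $x\in\Sigma$ and $s\leq0$ is small. Put
$$J=\frac{|\det(\partial F_i/\partial x_j)|}{\sqrt{\det_{\mathbb R}dF}}.$$
If $F$ is holomorphic, for instance if $n=1$, then $J=1$. The \emph{Szeg\H o function} $\mathcal D$ on $\{\rho\geq0\}$ is defined line by line: it is the outer function which is positive at infinity and satisfies $|\mathcal D|^2=2^{-\kappa}wJ$ on $\Sigma$.

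Finally, an \emph{analytic symbol} is a formal series $\sum B_qk^{-q}$ whose coefficients are holomorphic on a common domain and satisfy $|B_q|\leq A^{q+1}q!$ there.

\begin{thm}\label{Main}
There are positive constants $r_0,\delta,C$ with the following properties. Let $\mathcal N$ be the set of pairs $z,z'\in\{V\geq-\delta\}$ with $\dist(\varpi z,\varpi z')\leq r_0$. The polarization $\mathbf E(z,\bar z')$ of $e^{2V}$ extends to $\mathcal N$, and there is an analytic symbol $\sum B_q(z,\bar z')k^{-q}$ such that, uniformly on $\mathcal N$,
\begin{equation}\label{main eq}
K_k(z,z')=k^{d+\kappa}\,\mathbf E(z,\bar z')^k\sum_{q=0}^{[k/C]}\frac{B_q(z,\bar z')}{k^q}+e^{k(V(z)+V(z'))}O(e^{-\delta k}).
\end{equation}
For all other pairs $z,z'\in\{V\geq-\delta\}$ the formula holds without the first term. For $z=F(x)\notin D$,
\begin{equation}\label{leading}
B_0(z,\bar z)=\frac{J(x)}{|\mathcal D(x)|^2}.
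\end{equation}
\end{thm}

Summing over the degree gives the asymptotics of the Christoffel function and a universal scaling limit at the boundary.

\begin{thm}\label{CD}
Locally uniformly for $z=F(x)\notin\overline D$,
$$\mathbf K_k(z,z)=\frac{J(x)}{|\mathcal D(x)|^2}\,\frac{k^{d+\kappa}e^{2kV(z)}}{1-e^{-2V(z)}}\big(1+O(k^{-1})\big).$$
If $z_k,z_k'\to F(x)\in\partial D$, the sequences $kV(z_k)$ and $kV(z_k')$ are bounded, and $k\log\mathbf E(z_k,\bar z_k')\to\zeta$, then
$$k^{-n-\kappa}\,\mathbf K_k(z_k,z_k')\longrightarrow\frac{2^\kappa}{w(x)}\int_0^1t^{d+\kappa}e^{t\zeta}\,dt.$$
\end{thm}

In one variable we obtain Carleman's theorem for every analytic weight. This replaces the shrinking neighborhood of \cite{HW} by a fixed one.

\begin{thm}\label{planar}
Let $n=1$ and let $\Phi_k$ be the monic orthogonal polynomial of degree $k$. There is an analytic symbol $\sum\beta_qk^{-q}$ with $\beta_0=\mathcal D(\infty)/\mathcal D\circ F^{-1}$ such that, uniformly on $\{V\geq-\delta\}$,
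$$\Phi_k(z)=F^{-1}(z)^k\Big(\sum_{q=0}^{[k/C]}\frac{\beta_q(z)}{k^q}+O(e^{-\delta k})\Big).$$
In particular, for large $k$ the zeros of $\Phi_k$ lie in a fixed compact subset of $D$.
\end{thm}

The main step is the factorial bound on the coefficients (Theorem \ref{factorial}), and the idea for it comes from Hezari and Xu \cite{HX}. They use a linear recursion of Charles \cite{Ch} for the Bergman kernel coefficients, whose $r$-th term differentiates the earlier coefficients only $r$ times, although stationary phase in general costs $2r$ derivatives. Our orthogonality relations do not have this form at first, because the leaves do not vary holomorphically. We therefore expand in an analogue of the Faber polynomials. The relations then become an infinite system, coupling different degrees, whose entries have the property used in \cite{HX}. Its leading part is a Toeplitz matrix, which we invert by Wiener--Hopf factorization on each leaf.

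Several other ingredients have antecedents. Solving a scalar Riemann--Hilbert problem at each order is the method of \cite{HW} in one variable. Hedenmalm \cite{He} estimated such a hierarchy in a scale of Banach spaces, for varying planar weights, with error $e^{-\delta\sqrt k}$. Our Faber operators quantize the contact map $F:\Sigma\to\partial D$ in the spirit of \cite{Ze97}, where determinants like $J$ also occur. For related work in several variables see \cite{Be,BPSS}.

\section{The phase function along the leaves}\label{sec phase}

Convexity is used only through strict pseudoconvexity and the following theorem of Lempert \cite{Le81,Le85}. The description in terms of $\rho$ and $F$ is that of \cite{BLM}. For $n=1$ it is the Riemann mapping theorem.

\begin{thm}\label{Lempert}
The function $V_D$ is real analytic on $\C^n\setminus D$ up to the boundary, and $\rho$ is smooth on $\C^n\setminus\{0\}$. There is a diffeomorphism $F:\{\rho\geq0\}\to\C^n\setminus D$ with $V_D\circ F=\rho$ such that, for each $y\in\Sigma$, the map $\lambda\mapsto F(\lambda y)-\lambda y$ is bounded and holomorphic on $|\lambda|>1$.
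\end{thm}

Since $V$ is plurisubharmonic outside $D$ and harmonic on the leaves, the leaves are tangent to the kernel of $\partial\bar\partial V$. Hence $F(y)\mapsto F(e^{i\theta}y)$ is, up to a constant change of time, the Reeb flow of $d^cV|_{\partial D}$, and so it is real analytic. We recover $y$ as the first Fourier coefficient of this orbit. Therefore $\Sigma$, $\rho$ and $F|_\Sigma$ are real analytic.

Let $\Delta=\{(y,\bar y):y\in\Sigma\}\subset\C^{2n}$. We say that $a(y,\eta)$ has \emph{bidegree} $(i,j)$ if it is holomorphic for $[y]$ near $[\bar\eta]$ and homogeneous of degree $i$ in $y$ and $j$ in $\eta$. The polarization $E_0(y,\eta)$ of $e^{2\rho}$ has bidegree $(1,1)$. Expanding $F|_\Sigma$ in a Fourier series, we find that $F(x)=F(x,\bar x)$, where
$$F(y,\eta)=y+\sum_{j\geq0}F_j(y,\eta).$$
Here $F_j$ has bidegree $(-j,0)$ and is $O(e^{-cj})$ on a fixed neighborhood of $\Delta$. Near the hyperplane at infinity $H=\{t=0\}\subset\PP^n$, the map $F(\cdot,\eta)$ reads
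\begin{equation}\label{at infinity}
[t:y]\mapsto\Big[t:y+\sum_jt^{j+1}F_j(y,\eta)\Big].
\end{equation}
Thus $F$ extends across $\Sigma$ and across $H$ as a real analytic diffeomorphism, equal to the identity on $H$.

Write $g_x(\xi,\xi')=2\sum\rho_{i\bar j}(x)\xi_i\bar\xi_j'$ and $A_x=(\partial F_i/\partial x_j)$.

\begin{lemma}\label{contact}
We have $F^*\partial V=\partial\rho$. The form $g_x$ is positive definite on $\C^n/\C x$, and $A_x$ is invertible for $\rho(x)\geq0$.
\end{lemma}

\begin{proof}
The form $F^*\partial V$ equals $d\lambda/2\lambda$ on each line $\lambda\mapsto\lambda y$, and these lines are in the kernel of its differential. By Cartan's formula it is invariant under dilations. So it equals $F_\lambda^*\partial(\rho\circ F_\lambda^{-1})$, where $F_\lambda(x)=F(\lambda x)/\lambda$. As $\lambda\to+\infty$, the map $F_\lambda$ tends to the identity with its derivatives, which gives the first claim.

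It follows that $F^*(i\partial\bar\partial V)=i\partial\bar\partial\rho$. Both forms are semipositive, and $\partial\bar\partial V$ has rank $d$ on $\partial D$ by strict pseudoconvexity. This gives the second claim.

If $A_x\xi=0$, then $dF(i\xi)=-i\,dF(\xi)$. Evaluating the last identity on $(\xi,i\xi)$ gives $g_x(\xi,\xi)\leq0$, so $\xi\in\C x$. On this line $A_x=dF$ is injective, hence $\xi=0$.
\end{proof}

We can now write $A_x^{-1}dF_x(\xi)=\xi+M_x\bar\xi$. Note that $M_x\bar x=0$.

\begin{prop}\label{phase}
There is a function $E(z,\eta)$, holomorphic for $V(z)>-c$ and $\dist(\varpi z,[\bar\eta])<c$ and homogeneous of degree one in $\eta$, which extends across $H$ as a zero-free local section of $\mathcal O(1)$ and has the following properties.
\begin{itemize}
\item[(i)] $E(F(y,\eta),\eta)=E_0(y,\eta)$. In particular $E(F(\lambda u),\bar u)=\lambda$ for $u\in\Sigma$.
\item[(ii)] With $\xi=u-x$,
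$$\log\frac{E(F(x),\bar u)}{E_0(x,\bar u)}=-\tfrac12g_x(M_x\bar\xi,\xi)+O(|\xi|^3).$$
\item[(iii)] The real quadratic form $N_x(\xi)=\Real g_x(\xi+M_x\bar\xi,\xi)$ is positive definite on $\C^n/\C x$. Its determinant relative to $g_x$ is $J(x)^{-2}$.
\item[(iv)] For $u\in\Sigma$,
$$c\dist(\varpi z,[u])^2\leq V(z)-\log|E(z,\bar u)|\leq C\dist(\varpi z,[u])^2.$$
\end{itemize}
\end{prop}

\begin{proof}
Consider $(y,[\eta])\mapsto(F(y,\eta),[\eta])$ near the closure of $\{(x,[\bar x]):\rho(x)\geq0\}$ in $\PP^n\times\PP^d$. This map is injective on that compact set, and it is locally biholomorphic there by Lemma \ref{contact} and \eqref{at infinity}. So it is biholomorphic on a neighborhood. Write its inverse as $y=Y(z,\eta)$ and set $E(z,\eta)=E_0(Y(z,\eta),\eta)$. This gives (i).

Put $\psi=\log E_0$ and $\Psi=\log E$ locally, and let $\Xi(y,\eta)$ be the polarization of $x\mapsto2(\partial V/\partial z)(F(x))$. Polarizing Lemma \ref{contact} gives $\Xi\,\partial_yF=\psi_y$ and $\Xi\,\partial_\eta F=0$. If we differentiate (i) in $y$, we get $\Psi_z(F(y,\eta),\eta)=\Xi$. If we then differentiate it in $\eta$, we get
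$$\Psi_\eta(z,\eta)=\psi_\eta(Y(z,\eta),\eta).$$
Fix $x$ and let $\Theta(\eta)=\Psi(F(x),\eta)-\psi(x,\eta)$, so that $\Theta(\bar x)=0$. Since $Y(F(x),\bar x+\bar\xi)=x-M_x\bar\xi+O(|\xi|^2)$, we have
$$d\Theta(\bar x+\bar\xi)\cdot\bar\xi'=-g_x(M_x\bar\xi,\xi')+O(|\xi|^2|\xi'|).$$
This proves (ii), and shows that $g_x(M_x\bar\xi,\xi')$ is symmetric in $\xi,\xi'$.

Hence $N_x$ is represented, relative to $g_x$, by the map which $A_x^{-1}dF_x$ induces on $\C^n/\C x$. As $A_x^{-1}dF_x$ is the identity on $\C x$, the determinant is $J^{-2}\neq0$. Along each ray $M_x\to0$ at infinity, so (iii) follows by continuity.

By (ii), the function $2V(z)-2\log|E(z,\bar u)|$ of $[u]$ vanishes to second order at $\varpi z$, with quadratic part $N_x$. It extends smoothly to $z\in H$, where its quadratic part is $g$. Compactness gives (iv).
\end{proof}

The image of $\sigma$ on $\PP^d$ induces on $T_{[x]}\PP^d=\C^n/\C x$ the Lebesgue measure for which $\int e^{-g_x(\xi,\xi)}d\xi=1$. With this measure,
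\begin{equation}\label{Gauss}
\int e^{-N_x(\xi)}\,d\xi=J(x),\qquad\int e^{-g_x(\xi,\xi)-\frac12g_x(M_x\bar\xi,\xi)}\,d\xi=1.
\end{equation}
The first identity is (iii). The second integral converges absolutely by (iii), and equals $1$ by the mean value property of antiholomorphic functions.

\section{Faber operators}

\subsection{Conventions and known results}
We write $\equiv$ for equality up to $O(e^{-\delta k})$ for some $\delta>0$. This refers to the supremum norm for kernels and to the operator norm for operators. Each variable $z\in\C^n$ is allowed an extra factor $e^{kV_D(z)}$. A kernel and its integral operator on $L^2(\Sigma,\sigma)$ are denoted by the same letter.

An analytic symbol is evaluated by summing over $q\leq\eps k$, where $\eps>0$ is small. The $q$-th term is then $O(2^{-q})$, so the choice of $\eps$ is immaterial modulo $\equiv$.

The letter $\chi$ denotes a cutoff on $\PP^d\times\PP^d$ which equals $1$ near the diagonal and is supported close to it. We write $\chi(y,u)$ for $\chi([y],[u])$. By Proposition \ref{phase}(iv) and its analogue for $E_0$, the choice of $\chi$ in the kernels below is also immaterial.

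Let $\mathcal H_m\subset L^2(\Sigma)$ be the space of homogeneous polynomials of degree $m$, and let $S_m$ be the orthogonal projection onto it. This is the Bergman projection of $\mathcal O(m)\to\PP^d$ for the real analytic, positively curved metric defined by $\rho$. By \cite{RSN,De} (see also \cite{HX}) there is an analytic symbol $b$ of bidegree $(0,0)$, with $b_0=1$, such that
\begin{equation}\label{Bergman}
S_m(y,u)=m^d\chi(y,u)E_0(y,\bar u)^m\,b(y,\bar u,m)+O(e^{-\delta m})\quad\text{on }\Sigma\times\Sigma.
\end{equation}

We use analytic stationary phase with parameters in the following form; see \cite[\S2]{Sj}. If $d=0$, the integrals over $\xi$ below are absent.

\begin{lemma}\label{ASP}
Let $B\subset\mathbb R^{2d}$ be a closed ball centered at $0$, and let $W$ be a complex neighborhood of $0$. Let $f(\xi,\zeta)$ be holomorphic near $B\times\{\zeta_0\}$, with $f(0,\zeta_0)=0$, $d_\xi f(0,\zeta_0)=0$ and $\Real f(\xi,\zeta_0)\leq-c|\xi|^2$ on $B$. For $\zeta$ near $\zeta_0$, the function $f(\cdot,\zeta)$ has a unique critical point near $0$, and the critical value $f_c(\zeta)$ is holomorphic. For $A$ holomorphic on $W$ and bounded on $W\cup B$,
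$$m^d\int_Be^{mf}A\,d\xi=e^{mf_c}\Big(\sum_{r\leq\eps m}m^{-r}\Lambda_rA+O(e^{-\delta m})\sup_{W\cup B}|A|\Big).$$
Here $\Lambda_r$ is a differential operator of order at most $2r$ evaluated at the critical point. It depends holomorphically on $\zeta$, and $|\Lambda_rA|\leq C^{r+1}r!\sup_W|A|$.
\end{lemma}

Applied term by term, the lemma takes analytic symbols to analytic symbols. The coefficients are uniquely determined, so those obtained near different base points $\zeta_0$ patch together.

Fix a small $\gamma>0$ such that Proposition \ref{phase} holds for $V\geq-7\gamma$, and such that $w(e^s\lambda x)$, for $x\in\Sigma$, continues holomorphically from real $s$ and $|\lambda|=1$ to a neighborhood of $\{|s|\leq2\gamma,\ |\log|\lambda||\leq4\gamma\}$. When $\kappa=0$ we always set $s=0$ and omit integrals over $s$.

If $f\in\Pol_k$, then $f(F(\lambda x))=\sum_{l\leq k}f_l(x)\lambda^l$, and $f_k$ is the homogeneous part of $f$ of degree $k$. By Parseval's identity,
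\begin{equation}\label{growth}
\|f(F(e^{s'}\cdot))\|_{L^2(\Sigma)}\leq e^{k(s'-s)}\|f(F(e^s\cdot))\|_{L^2(\Sigma)},\qquad s'\geq s\geq-\gamma.
\end{equation}
Writing $\|f\|$ for the norm in $L^2(\mu)$, we deduce that for every $\eps'>0$,
\begin{equation}\label{BM}
\|f\circ F\|_{L^2(\Sigma)}\leq Ck^{1/2}\|f\|,\qquad|f(z)|\leq C_{\eps'}e^{\eps'k}e^{kV_D(z)}\|f\|.
\end{equation}
For the second bound, use the submean inequality at the points of $\{V=\eps'/4\}$, the maximum principle, and the definition of $V_D$.

\subsection{Construction and Gram matrix}

\begin{lemma}\label{Faber}
For large $m$ there are polynomials $U_m(\cdot,u)\in\Pol_m$, depending continuously on $u\in\Sigma$, such that
$$U_m(z,u)=\chi(\varpi z,u)E(z,\bar u)^m+O(e^{-\delta m})e^{mV_D(z)}\quad\text{on }\{V\geq-\gamma\},$$
and $U_m=O(e^{-\delta m})$ on the rest of $D$. For $f\in\Pol_l$ with $l\leq m$,
\begin{equation}\label{crude}
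|\langle f,U_m(\cdot,u)\rangle|\leq Cm\big(e^{-\gamma(m-l)}+e^{-\delta m}\big)\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
Multiply $\chi E^m$ by a cutoff which equals $1$ on $\{V\geq-\gamma\}$ and is supported in $\{V\geq-2\gamma\}$. This gives a smooth section of $\mathcal O(m)$ on $\PP^n$. By Proposition \ref{phase}(iv), its $\bar\partial$ is $O(e^{-4\delta m})e^{mV_D}$ for some $\delta>0$.

The function $V_D$ defines a continuous semipositive metric on $\mathcal O(1)$. Convolving over $U(n+1)$ and taking a convex combination with the Fubini--Study weight, we find a smooth positively curved weight $V'$ with $|V'-V_D|\leq\delta$. By H\"ormander's estimate, the minimal solution of the $\bar\partial$ equation for the weight $V'$ has $L^2$ norm $O(e^{-3\delta m})$. The elliptic estimate on balls of radius $1/m$ bounds it pointwise by $Ce^{-\delta m}e^{mV_D}$. Subtracting it from our section gives $U_m$.

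Up to $O(e^{-\delta m})\|f\|$, the inner product in \eqref{crude} equals
$$\int_{-\gamma}^0\int_\Sigma\chi(x,u)\oint_{|\lambda|=1}f(F(e^s\lambda x))\,\overline{E(F(e^s\bar\lambda^{-1}x),\bar u)}^{\,m}\,w\,\frac{d\lambda}{2\pi i\lambda}\,d\sigma(x)\,ds.$$
The integrand is holomorphic in $\lambda$. Move the contour to $|\lambda|=e^\gamma$, where $|E|\leq e^{s-\gamma}$, and use \eqref{growth} and \eqref{BM}.
\end{proof}

We regard $U_m$ as an operator from $L^2(\Sigma)$ to $\Pol_m\subset L^2(\mu)$.

\begin{lemma}\label{Gram}
There are analytic symbols $G_\nu=\sum_rG_{\nu,r}m^{-r}$, $\nu\in\mathbb Z$, of bidegree $(\nu,0)$, with
$$|G_{\nu,r}|\leq C^{r+1}r!\,e^{-\gamma|\nu|}$$
on a fixed neighborhood of $\Delta$, such that uniformly for $k/2\leq l,m\leq k$,
$$U_l^*U_m(y,u)\equiv m^{-d-\kappa}\chi(y,u)E_0(y,\bar u)^mG_{l-m}(y,\bar u,m).$$
For $y\in\Sigma$,
\begin{equation}\label{G0}
G_{\nu,0}(y,\bar y)=2^{-\kappa}\int_0^{2\pi}e^{-i\nu\theta}(wJ)(e^{i\theta}y)\,\frac{d\theta}{2\pi}.
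\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{phase}(iv) both sides are negligible unless $[y]$ is close to $[u]$. By homogeneity we may take $y$ and $u$ near a point $y_0\in\Sigma$. Let $x(\xi)$, $\xi\in B$, be a real analytic local section of $\Sigma\to\PP^d$ with $x(0)=y_0$, and put
$$X_1=E\big(F(e^s\lambda x(\xi)),\bar u\big),\qquad X_2=\overline{E\big(F(e^{\bar s}\bar\lambda^{-1}x(\xi)),\bar y\big)}.$$
These functions are holomorphic in $(s,\lambda,y,\bar u)$ and real analytic in $\xi$. With $\nu=l-m$,
$$U_l^*U_m(y,u)\equiv\int_{-\gamma}^0\oint_{|\lambda|=1}\int_B\chi(x(\xi),u)\chi(x(\xi),y)\,(X_1X_2)^m\,X_2^\nu\,w\;d\sigma(\xi)\,\frac{d\lambda}{2\pi i\lambda}\,ds.$$

The cutoffs do not depend on $\lambda$. So we may move the contour to $|\lambda|=e^{4\gamma}$ if $\nu\geq0$, and to $|\lambda|=e^{-4\gamma}$ if $\nu<0$. If $B$, $W$ and the support of $\chi$ are small and $y$ is near $y_0$, then $\log|X_2|$ differs from $\Real s-\log|\lambda|$ by at most $\gamma$ on $W\cup B$. Hence $|X_2^\nu|\leq e^{-\gamma|\nu|}$ for $|s|\leq2\gamma$.

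We apply Lemma \ref{ASP} with phase $\log(e^{-2s}X_1X_2)$, parameters $(s,\lambda,y,\bar u)$, and $X_2^\nu$ in the amplitude. At $y=u=y_0$ its hypotheses hold for all our $s$ and $\lambda$, by Proposition \ref{phase}(ii) and (iv). The critical value is holomorphic in $(y,\bar u)$ and equals $2\rho(y)$ when $u=y$. It therefore equals $\log E_0(y,\bar u)$. This gives the expansion when $\kappa=0$.

When $\kappa=1$ it remains to integrate against $e^{2ms}ds$. For $A$ holomorphic on $|s|\leq2\gamma$, repeated integration by parts gives
$$m\int_{-\gamma}^0e^{2ms}A(s)\,ds=\sum_{r\leq\eps m}\frac{(-1)^rA^{(r)}(0)}{2^{r+1}m^r}+O(e^{-\delta m})\sup|A|.$$
By Cauchy's estimates this operation preserves the stated bounds.

For \eqref{G0}, take $u=y=y_0$, return to $|\lambda|=1$, and use the first integral in \eqref{Gauss}.
\end{proof}

\subsection{Expansion of polynomials}

\begin{lemma}\label{complete}
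For large $k$, every $f\in\Pol_{k-1}$ can be written as
$$f=f_0+\sum_{k/2<m<k}m^dU_mp_m,\qquad f_0\in\Pol_{[k/2]},\quad p_m\in\mathcal H_m,$$
with $\|f_0\|+\sum\|p_m\|\leq Ck^C\|f\|$.
\end{lemma}

\begin{proof}
Put $\Gamma_lf=S_l(f\circ F)$. If $f\in\Pol_m$, then $\Gamma_lf=0$ for $l>m$, and $\Gamma_mf$ is the part of $f$ of degree $m$. We claim that
\begin{equation}\label{almost identity}
\sum_{l=0}^m\big\|m^d\,\Gamma_lU_m-\delta_{lm}S_m\big\|\to0\qquad(m\to\infty).
\end{equation}
Here we may replace $U_m$ by $\chi E^m$. The projection $S_l$ only sees the $l$-th Fourier mode along the circles of $\Sigma$, and this mode can be computed on $e^{-\gamma}\Sigma$. By Proposition \ref{phase}(iv) and Schur's test, the $l$-th term is thus $O(e^{-\gamma(m-l)})$. By dominated convergence it suffices to treat a fixed $\nu=l-m$.

Insert \eqref{Bergman} and repeat the proof of Lemma \ref{Gram} with $s=0$, $w=1$ and $X_2=\lambda^{-1}E_0(y,\overline{x(\xi)})$. Up to an exponentially small error, the kernel of $m^d\,\Gamma_lU_m$ is
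$$m^d\chi(y,u)E_0(y,\bar u)^m\big(c_\nu(y,\bar u)+O(m^{-1})\big),$$
with $c_\nu$ of bidegree $(\nu,0)$. The Gaussian integral that occurs is now the second one in \eqref{Gauss}. So $c_\nu=\delta_{\nu0}$ on $\Delta$, and hence near $\Delta$. Schur's test shows that the term is $O(m^{-1})$, which proves \eqref{almost identity}.

Let $[f]=\sum_{l\geq0}\|\Gamma_lf\|$, and let $m$ be so large that the sum in \eqref{almost identity} is at most $1/4$. Given $f\in\Pol_m$, there is $p\in\mathcal H_m$ with $m^d\,\Gamma_mU_mp=\Gamma_mf$ and $\|p\|\leq2\|\Gamma_mf\|$. Then $f'=f-m^dU_mp$ lies in $\Pol_{m-1}$, and
$$[f']\leq[f]-\|\Gamma_mf\|+\tfrac14\|p\|\leq[f]-\tfrac14\|p\|.$$
Iterating from degree $k-1$ down to $[k/2]$, we obtain $\sum\|p_m\|\leq4[f]\leq Ck\|f\|$ by \eqref{BM}. The bound on $f_0$ follows from the triangle inequality.
\end{proof}

\section{The recursive formula}

Let $\mathcal U_t$ be the $t$-neighborhood of $\Delta$ in $\C^{2n}$, and let $|a|_t=\sup_{\mathcal U_t}|a|$. We take $0<t\leq t_0$, where $t_0\leq\min(1,\gamma/4)$ is small. The following lemma is where we use the observation of \cite{HX}. Its point is that the loss is $\tau^{-r}$ and not $\tau^{-2r}$.

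\begin{lemma}\label{key}
There are differential operators $L_{r,\nu}$ in $y$, taking bidegree $(0,j)$ to bidegree $(0,j-\nu)$, such that
\begin{equation}\label{key estimate}
|L_{r,\nu}a|_t\leq C^{r+1}r!\,e^{-\gamma|\nu|/2}\,\tau^{-r}|a|_{t+\tau},\qquad0<t<t+\tau\leq t_0.
\end{equation}
The operator $L_{0,\nu}$ is multiplication by $T_\nu=E_0^{-\nu}G_{\nu,0}$. For fixed $t$, uniformly for $k/2\leq l,m\leq k$ and for $a$ of any bidegree $(0,j)$ with $|a|_t\leq1$,
$$\int_\Sigma U_l^*U_m(y,u)\,\chi(u,v)E_0(u,\bar v)^ma(u,\bar v)\,d\sigma(u)\equiv\frac{\chi(y,v)E_0(y,\bar v)^l}{m^{2d+\kappa}}\sum_{r\leq\eps k}\frac{L_{r,l-m}a(y,\bar v)}{m^r}.$$
\end{lemma}

\begin{proof}
Insert Lemma \ref{Gram} and work in an affine chart of $\PP^d$, with $\psi=\log E_0$ and $\eta=\bar v$. The phase is
$$\psi(y,\bar u)-\psi(u,\bar u)+\psi(u,\eta).$$
Treat $\xi=u-y$ and $\xi'=\bar u-\eta$ as independent variables. The phase equals $\psi(y,\eta)$ whenever $\xi=0$ or $\xi'=0$. So it has the form
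$$\psi(y,\eta)-\sum\psi_{y_i\eta_j}(y,\eta)\xi_i\xi_j'-S(\xi,\xi'),$$
where $S$ vanishes to third order and $S(0,\xi')=0$.

Let $\Box=\sum\psi^{ij}\partial_{\xi_i}\partial_{\xi_j'}$ be the constant coefficient operator dual to the quadratic part, and let $\omega$ be the density of $\sigma$ in the chart. Absorbing $\omega$ into $\Lambda_r$, we have by \cite[Theorem 7.7.5]{Ho} and analytic continuation from $\eta=\bar y$,
$$\Lambda_rA=\frac1{\omega(y,\eta)}\sum_{i=0}^{2r}\frac{(-1)^i}{i!\,(r+i)!}\,\Box^{r+i}\big(S^i\omega A\big)\Big|_{\xi=\xi'=0}.$$
The operator $\Box^{r+i}$ contains $r+i$ derivatives in $\xi$, and at least $i$ of them must fall on $S^i$. Since $a(u,\eta)$ does not depend on $\xi'$, it follows that
$$\Lambda_r(G\,a)=\sum_{|\alpha|\leq r}\Lambda_r(G\,\xi^\alpha)\,\frac{\partial_y^\alpha a(y,\eta)}{\alpha!}$$
for any holomorphic $G$. Lemma \ref{ASP} bounds $\Lambda_r(G\,\xi^\alpha)$ by $C^{r+1}r!\sup_W|G|$. Cauchy's estimates bound the last factor on $\mathcal U_t$ by $(C/\tau)^{|\alpha|}|a|_{t+\tau}$.

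Now set
$$L_{r,\nu}a=E_0^{-\nu}\sum_{r_1+r_2=r}\Lambda_{r_1}(G_{\nu,r_2}\,a).$$
For small $t_0$ we have $|E_0^{-\nu}|\leq e^{\gamma|\nu|/2}$ on $\mathcal U_{t_0}$, which gives \eqref{key estimate}. The expansion is that of Lemma \ref{ASP}.
\end{proof}

Let $\mathcal A_t$ be the Banach algebra of series $a=\sum_{j\in\mathbb Z}a_j$, with $a_j$ of bidegree $(0,j)$, under the norm
$$\|a\|_t=\sum_je^{t|j|}|a_j|_t.$$
Let $P_i$ be the projection onto the terms with $j\geq i$. Define numbers $c_{r,s}$ by $(1-X)^{-2d-\kappa-r}=\sum_sc_{r,s}X^s$, so that $0\leq c_{r,s}\leq2^{2d+\kappa+r+s}$. For $a\in P_0\mathcal A_t$ put
$$R_pa=\sum_{r+s=p}c_{r,s}\sum_{j\geq0}\sum_{\nu\in\mathbb Z}j^sL_{r,\nu}a_j.$$
Thus $R_0$ is multiplication by $T=\sum_\nu T_\nu\in\mathcal A_{t_0}$. From \eqref{key estimate}, together with $j^s\leq s!\,\tau^{-s}e^{\tau j}$ and $e^{t|j-\nu|}\leq e^{tj}e^{\gamma|\nu|/4}$, we obtain
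\begin{equation}\label{Rp}
\|R_pa\|_t\leq C^{p+1}p!\,\tau^{-p}\|a\|_{t+\tau}.
\end{equation}

Suppose that $a^{(q)}\in P_0\mathcal A_t$ satisfy $\|a^{(q)}\|_t\leq C^{q+1}q!$. Put $a_j(\cdot,k)=\sum_{q\leq\eps k}a_j^{(q)}k^{-q}$ and
\begin{equation}\label{Q}
Q_k[a](z,v)=k^d\sum_{0\leq j\leq\eps k}\int_\Sigma U_{k-j}(z,u)\,\chi(u,v)E_0(u,\bar v)^{k-j}a_j(u,\bar v,k)\,d\sigma(u).
\end{equation}
This is a polynomial in $z$ of degree at most $k$.

\begin{prop}\label{orth}
Uniformly for $0\leq i\leq k/2$,
$$U_{k-i}^*Q_k[a](y,v)\equiv k^{-d-\kappa}\chi(y,v)E_0(y,\bar v)^{k-i}\sum_{q\leq\eps k}k^{-q}\Big(\sum_{p=0}^qR_pa^{(q-p)}\Big)_i(y,\bar v).$$
\end{prop}

\begin{proof}
By Lemma \ref{key} with $m=k-j$, the formula holds with the sum on the right replaced by
$$\sum_{j,r,q\leq\eps k}\ \sum_{s\geq0}c_{r,s}\,j^s\,k^{-r-s-q}\,L_{r,j-i}a_j^{(q)}.$$
Since $j/k\leq\eps$, the terms with $s>\eps k$ are exponentially small in total. For $r,s,q\leq\eps k$, we have as in \eqref{Rp}
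$$\sum_{j\geq0}e^{tj/2}c_{r,s}\,j^s\,k^{-r-s-q}\,|L_{r,j-i}a_j^{(q)}|_{t/2}\leq C^{r+s+q+1}\frac{r!\,s!\,q!}{k^{r+s+q}}\leq C2^{-r-s-q}.$$
So, at an exponentially small cost, we may add the terms with $j>\eps k$ and discard those with $r+s+q>\eps k$. What remains is the stated sum.
\end{proof}

We shall make $Q_k[a]$ orthogonal to lower degrees with two normalizations, which will be dual to each other. With $b_q$ as in \eqref{Bergman}, we require for all $q\geq0$
\begin{align}
P_1\sum_{p=0}^qR_pa^{(q-p)}&=0,\qquad a_0^{(q)}=b_q,\label{rec1}\\
P_0\sum_{p=0}^qR_p\tilde a^{(q-p)}&=b_q.\label{rec2}
\end{align}

\section{Estimates on the coefficients}

By \eqref{G0}, for $y\in\Sigma$ and $|\lambda|=1$,
$$T(y,\bar y/\lambda)=2^{-\kappa}(wJ)(\lambda y)>0.$$
Hence $h=\log T$ is holomorphic near these points, and its Laurent coefficients $h_j$ with respect to the scaling of $\eta$ decay exponentially. After shrinking $t_0$ we have $h\in\mathcal A_{t_0}$. Put $h_+=P_0h$ and $h_-=h-h_+$. The definition of the Szeg\H o function gives
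\begin{equation}\label{Szego}
\mathcal D(\lambda y)=\exp\big(h_+-\tfrac12h_0\big)(y,\bar y/\lambda),\qquad|\lambda|\geq1.
\end{equation}

\begin{thm}\label{factorial}
The recursions \eqref{rec1} and \eqref{rec2} have solutions in $P_0\mathcal A_{t_0/2}$ with $a^{(0)}=e^{h_0-h_+}$, $\tilde a^{(0)}=e^{-h_+}$, and
$$\|a^{(q)}\|_{t_0/2}+\|\tilde a^{(q)}\|_{t_0/2}\leq C^{q+1}q!.$$
\end{thm}

\begin{proof}
Multiplication by $e^{\pm h_+}$ preserves the range of $P_i$, and multiplication by $e^{\pm h_-}$ preserves its kernel. So $a\mapsto P_i(Ta)$ is invertible on $P_i\mathcal A_t$, with inverse $a\mapsto e^{-h_+}P_i(e^{-h_-}a)$. The norm of the inverse is bounded uniformly for $t\leq t_0$. Both recursions are therefore uniquely solvable, and the stated functions solve them for $q=0$. Either solution satisfies
$$\|a^{(q)}\|_t\leq C_1\Big(|b_q|_t+\sum_{p=1}^q\|R_pa^{(q-p)}\|_t\Big).$$

Let $C_0=1+\|a^{(0)}\|_{t_0}$. We prove by induction on $q$ that, for a large constant $A$,
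\begin{equation}\label{induction}
\|a^{(q)}\|_t\leq C_0A^q\,q!\,(t_0-t)^{-q},\qquad0<t<t_0.
\end{equation}
Apply \eqref{Rp} with $\tau=(t_0-t)p/q$. Since $(1-p/q)^{-(q-p)}\leq e^p$ and $(q/p)^p\leq\binom qp$, we get for $1\leq p\leq q$
\begin{align*}
\|R_pa^{(q-p)}\|_t&\leq C^{p+1}C_0A^{q-p}e^p\,p!\,(q-p)!\,(q/p)^p\,(t_0-t)^{-q}\\
&\leq C\Big(\frac{eC}A\Big)^p\,C_0A^q\,q!\,(t_0-t)^{-q}.
\end{align*}
Also $|b_q|_t\leq C^{q+1}q!$ and $t_0\leq1$. The induction closes once $2C_1C\sum_{p\geq1}(eC/A)^p\leq1$. Finally take $t=t_0/2$ in \eqref{induction}.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Let $Q=Q_k[a]$ and $\tilde Q=k^{2d+\kappa}Q_k[\tilde a]$. Their norms are bounded by a power of $k$. By Proposition \ref{orth}, the two recursions, and \eqref{Bergman},
\begin{equation}\label{relations}
U_l^*Q\equiv0,\quad U_l^*\tilde Q\equiv0\quad(k/2\leq l<k),\qquad U_k^*\tilde Q\equiv S_k.
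\end{equation}
By \eqref{crude}, the projections of $Q$ and $\tilde Q$ onto $\Pol_{[k/2]}$ are exponentially small. By Lemma \ref{complete} and \eqref{relations}, so are their projections onto $\Pol_{k-1}$. Thus, if $\Pi$ is the orthogonal projection onto $W_k$,
\begin{equation}\label{in Wk}
\Pi Q\equiv Q,\qquad\Pi\tilde Q\equiv\tilde Q.
\end{equation}

Since $a_0=b$, the term $j=0$ of $Q$ is $U_kS_k$ up to a negligible error. So \eqref{relations} gives $Q^*\tilde Q\equiv S_k$. The maps $X=\Pi Q$ and $\tilde X=\Pi\tilde Q$ from $\mathcal H_k$ to $W_k$ therefore satisfy $X^*\tilde X\equiv I$. As $\dim\mathcal H_k=\dim W_k$, both are invertible for large $k$, and
$$\Pi=\tilde X(X^*\tilde X)^{-1}X^*\equiv\tilde QS_kQ^*.$$
Both sides are operators on $\Pol_k$. By \eqref{BM} we may pass to their kernels:
\begin{equation}\label{K}
K_k(z,z')\equiv\int_\Sigma(\tilde QS_k)(z,v)\,\overline{Q(z',v)}\,d\sigma(v).
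\end{equation}

It remains to evaluate this integral for $V(z),V(z')\geq-\delta'$, with $\delta'$ small. The variables $z,z'$ range over a compact subset of $\PP^n$ if we add $H$, and near $H$ we use local frames of $\mathcal O(1)$.

Let $Z=E(z,\bar u)E_0(u,\bar v)$. With sufficiently narrow cutoffs we have $|Z|\geq e^{-t_0/4}$, also on a small complex neighborhood. By Theorem \ref{factorial}, the series $\sum_jZ^{-j}a_j$ is then an analytic symbol, and its terms with $j>\eps k$ are negligible. By \eqref{Q} and Lemma \ref{Faber},
$$Q(z,v)\equiv k^d\int_\Sigma\chi(\varpi z,u)\chi(u,v)\,Z^k\sum_{j\geq0}Z^{-j}a_j(u,\bar v,k)\,d\sigma(u).$$
This is negligible unless $\varpi z$ is close to $[v]$. At $z=F(\lambda v)$, Proposition \ref{phase} shows that Lemma \ref{ASP} applies, with critical point $[u]=[v]$ and the second Gaussian integral in \eqref{Gauss}.

The critical value of $Z$ is holomorphic in $(z,\bar v)$ and agrees with $E(z,\bar v)$ on the set $\{(F(x),\bar x)\}$. That set is maximally totally real because $A_x$ is invertible. So the critical value is $E(z,\bar v)$, and
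\begin{equation}\label{Q shape}
Q(z,v)\equiv\chi(\varpi z,v)E(z,\bar v)^k\beta(z,\bar v,k),\qquad\beta_0(F(\lambda v),\bar v)=a^{(0)}(v,\bar v/\lambda),
\end{equation}
for an analytic symbol $\beta$. The same holds for $Q_k[\tilde a]$. Composing with $S_k$ is another integral with the same phase, and it does not change the leading coefficient. Hence
$$(\tilde QS_k)(z,v)\equiv k^{2d+\kappa}\chi(\varpi z,v)E(z,\bar v)^k\tilde\beta(z,\bar v,k),\qquad\tilde\beta_0(F(\lambda v),\bar v)=\tilde a^{(0)}(v,\bar v/\lambda).$$

Insert these expressions in \eqref{K}. By Proposition \ref{phase}(iv), the integral is negligible if $\dist(\varpi z,\varpi z')$ is bounded below. At $z=F(\lambda y)$ and $z'=F(\lambda'y)$, the phase
$$\log\Big(E(z,\bar v)\,\overline{E(z',\bar v)}\big/\lambda\bar\lambda'\Big)$$
satisfies the hypotheses of Lemma \ref{ASP} at $[v]=[y]$, by Proposition \ref{phase}(ii) and (iv). By compactness there is $r_0>0$ such that, for $\dist(\varpi z,\varpi z')\leq r_0$,
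$$K_k(z,z')\equiv k^{d+\kappa}\,\mathbf E(z,\bar z')^kB(z,\bar z',k).$$
Here $B$ is an analytic symbol, and $\mathbf E$ is the critical value of $E(z,\bar v)\overline{E(z',\bar v)}$. This function is holomorphic in $(z,\bar z')$ and equals $|\lambda|^2=e^{2V(z)}$ when $z'=z$. So it is the polarization of $e^{2V}$.

On the diagonal, the first integral in \eqref{Gauss} and \eqref{Szego} give, for $x=\lambda y$,
$$B_0(z,\bar z)=J(x)\big(e^{-h_+}\,\overline{e^{h_0-h_+}}\big)(y,\bar y/\lambda)=\frac{J(x)}{|\mathcal D(x)|^2}.$$

All the errors are $O(e^{-3\delta k})e^{k(V_D(z)+V_D(z'))}$ for some $0<\delta\leq\delta'$. Since $V_D\leq V+\delta$ on $\{V\geq-\delta\}$, this gives the remainder in \eqref{main eq}. \qed

\subsection{Proof of Theorems \ref{CD} and \ref{planar}}
By Theorem \ref{Main},
$$K_j(z,z)=j^{d+\kappa}e^{2jV(z)}\big(B_0(z,\bar z)+O(j^{-1})\big).$$
If $V(z)$ is bounded below by a positive constant, the sum over $j\leq k$ is a geometric series up to a relative error $O(k^{-1})$. This is the first claim of Theorem \ref{CD}.

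Under the hypotheses of the second claim, the remainders in \eqref{main eq} for $j\leq k$ have a bounded sum. Also $\mathbf E(z_k,\bar z_k')^j=e^{j\zeta/k}+o(1)$, uniformly for $j\leq k$. The main terms thus form a Riemann sum, and $B_0=2^\kappa/w$ on $\partial D$ by \eqref{leading}.

Now let $n=1$ and fix $v\in\Sigma$. Then $b=1$, $E(z,\bar v)=F^{-1}(z)/v$, and $\beta(\infty,\bar v,k)=1$. By \eqref{in Wk}, \eqref{BM} and \eqref{Q shape}, the polynomial $v^k\Pi Q(\cdot,v)\in W_k$ equals
$$F^{-1}(z)^k\big(\beta(z,\bar v,k)+O(e^{-\delta k})\big)$$
on $\{V\geq-\delta\}$, for small $\delta$. Its leading coefficient is $1+O(e^{-\delta k})$, so $\Phi_k$ has the same expansion. By \eqref{Szego}, $\beta_0=\mathcal D(\infty)/\mathcal D\circ F^{-1}$. This function is bounded away from zero, which gives the statement on the zeros. \qed

\end{document}
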